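# Negative irreducible curvature, local quasiconvexity, and relative hyperbolicity of one-relator groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Wilton's conjecture that a finite 2-complex of negative irreducible curvature has a hyperbolic, locally quasiconvex fundamental group. The quasiconvexity constant of a subgroup is linear in the length of its generators. A relative version proves the Louder–Wilton conjecture that a one-relator group of primitivity rank two is hyperbolic relative to its two-generator peripheral subgroup. All its finitely generated subgroups are moreover relatively quasiconvex.

## 1. Introduction

Wise's theory of negative immersions concerns finite 2-complexes $X$ such that suitable complexes immersed in $X$ have Euler characteristic at most a negative multiple of their area. Its central expectation is that $\pi_1X$ is then hyperbolic and *locally quasiconvex*, meaning that every finitely generated subgroup is quasiconvex [Wis, AW].

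Wilton reformulated the hypothesis, allowing the test complexes to branch over the centres of 2-cells. This gives a computable invariant $\rho_+(X)$, the maximal irreducible curvature [W1, W2]. He conjectured that the expectation holds whenever $\rho_+(X)<0$ [W1, Conjecture 12.9].

Such groups were known to be coherent and 2-free [LW2, W1]. The geometric conclusions were known only in the presence of extra structure:

- Wise, and Martínez-Pedroza and Wise, proved them for locally CAT(0) complexes of negative sectional curvature [Wis, MW2].
- Linton proved them for one-relator complexes and for the partial mapping tori of Abdenbi and Wise [L1, L2].
- Ta Shma proved hyperbolicity when negative immersions is certified by an alternating bislim structure [TS].

We prove the conjecture in full.

**Theorem A.** *Let $X$ be a finite connected 2-complex with $\rho_+(X)<0$. Then $\pi_1X$ is hyperbolic and locally quasiconvex. There is a constant $C$ such that every subgroup generated by loops of total length $n$ is $Cn$-quasiconvex.*

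Now let $F$ be a free group of finite rank and $1\ne w\in F$. The *primitivity rank* $\pi(w)$ is the least rank of a subgroup containing $w$ as an imprimitive element. If $\pi(w)\neq2$, then $G=F/\langle\langle w\rangle\rangle$ is hyperbolic and locally quasiconvex [L1, L2]. If $\pi(w)=2$, there is a largest rank-two subgroup $J$ in which $w$ is imprimitive, and $P=J/\langle\langle w\rangle\rangle$ embeds in $G$ [LW1, §6]. Louder and Wilton conjectured that $G$ is hyperbolic relative to $P$ [LW1, Conjecture 1.12].

The closest previous results are Linton's relatively hyperbolic structures on mapping tori of free groups [L2], and the recently announced hyperbolicity of one-relator groups without Baumslag–Solitar subgroups [OAI]. The next theorem needs neither hypothesis, and its proof uses neither result.

**Theorem B.** *If $\pi(w)=2$, then $G$ is hyperbolic relative to the two-generator one-relator subgroup $P$, and every finitely generated subgroup of $G$ is relatively quasiconvex.*

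**Corollary C.** *The conjugacy problem is solvable in all one-relator groups if it is solvable in all two-generator one-relator groups. If $\pi(w)=2$, then $G$ has the finitely generated intersection property if and only if $P$ does.*

Both theorems come from Theorem 2.3. We do not settle Wise's original formulation, which tests only unbranched immersions, or the virtual fibring conjectures of [AW].

**Method.** The curvature hypothesis concerns complexes without boundary. Linear programming duality extends it to complexes with boundary, with an error linear in the size of the boundary (§3). We deduce an isoperimetric inequality that counts *orbits* of cells under any finitely generated subgroup (§5). This inequality gives both hyperbolicity and quasiconvexity (§6).

The use of linear programming and unfolding follows Calegari, Louder and Wilton [Cal, LW2, W2]. Lemma 3.1 is a variant of Wilton's origamis [W2].

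## 2. Definitions and the main theorem

Throughout, $X$ is a finite connected 2-complex whose 2-cells, called *faces*, are attached along immersed loops, and $G=\pi_1X$. Maps of graphs and complexes are combinatorial. Let $W_X$ be the disjoint union of the boundary cycles of the faces.

A *branched complex* $Y=(\Gamma,W)$ consists of a finite graph $\Gamma$, a finite disjoint union of cycles $W$, maps $W\to\Gamma\to X^1$, and a locally bijective map $W\to W_X$ over $X^1$. The components, edges and vertices of $W$ are the *faces*, *sides* and *corners* of $Y$. The *area* of $Y$ is the sum of the degrees with which its faces cover faces of $X$. Put
$$\tau(Y)=\chi(\Gamma)+\operatorname{Area}(Y).$$
If all faces have degree one, then $\tau(Y)=\chi(Y)$.

We call $Y$ *essential* if $\Gamma\to X^1$ factors as $\Gamma\xrightarrow{p}\bar\Gamma\to X^1$, where $\bar\Gamma\to X^1$ is an immersion, $p$ is $\pi_1$-injective on each component, and $W\to\bar\Gamma\times_{X^1}W_X$ is injective. Every finite 2-complex immersed in $X$ is essential.

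The *link* of a vertex $v$ has a vertex for each oriented edge starting at $v$, and an edge for each corner at $v$. A complex is *visibly irreducible* if every link is nonempty and connected, with no cut vertex and no vertex of valence less than two. It is *irreducible* if it is obtained from a visibly irreducible complex by folds of the 1-skeleton that are homotopy equivalences. In an irreducible complex, every edge carries at least two sides and every vertex carries a corner.

Wilton's invariant $\rho_+(X)$ is the supremum of $\tau(Y)/\operatorname{Area}(Y)$ over irreducible essential $Y$. We use Whitehead's lemma in the following form [W1, §4].

**Lemma 2.1.** *Let $Y$ be a finite connected 2-complex with at least one face, whose 1-skeleton $\Gamma$ has no leaves. Then $Y$ fails to be irreducible exactly when one of the following holds:*

- *$\pi_1\Gamma$ is a nontrivial free product with every face conjugate into a factor;*
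- *$Y$ has a single face, and that face generates $\pi_1\Gamma$.*

**Definition 2.2.** Let $Q\to X$ be an immersion of a finite 2-complex, possibly empty or disconnected. We say that $X$ is *negatively curved relative to $Q$* if:

- **(Q1)** every component of $Q$ is irreducible and has Euler characteristic zero;
- **(Q2)** every non-diagonal component of $Q^1\times_{X^1}Q^1$ is a tree;
- **(Q3)** every connected, irreducible, essential $Y$ has $\tau(Y)\le0$, and if $\tau(Y)=0$ then $Y\to X$ factors through $Q$.

If $\rho_+(X)<0$, these conditions hold with $Q=\varnothing$.

**Theorem 2.3.** *Suppose that $X$ is negatively curved relative to $Q$. Then $G$ is hyperbolic relative to the images of the fundamental groups of the components of $Q$. Every finitely generated subgroup of $G$ is relatively quasiconvex.*

We assume (Q1)–(Q3) until §7. The letter $C$ and the notation $O(\cdot)$ refer to constants depending only on $Q\to X$. The value of $C$ may change from line to line.

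### Pure vertices and markings

By (Q2), the map $W_Q\to W_X$ is injective. Call a vertex $v$ of a branched complex *pure* if all corners at $v$ map to corners of $Q$ located at one and the same vertex of $Q$. Let $i(Y)$ be the number of impure vertices. If $Y$ factors through $Q$, then $i(Y)=0$.

A *marked complex* is an essential branched complex $(\Gamma,W)$ together with:

- a finite graph $\Lambda$ and a locally bijective map $\Lambda\to Q^1$;
- a map $\Lambda\to\Gamma$ over $X^1$;
- an identification of $W_\Lambda=\Lambda\times_{Q^1}W_Q$ with a union of components of $W$, compatible with the maps to $\Gamma$ and $W_X$.

The faces in $W_\Lambda$ are *marked*. By (Q1), each edge of $\Lambda$ carries at least two marked sides, and each vertex of $\Lambda$ carries a marked corner. For Theorem A one may ignore markings: there $\Lambda=\varnothing$, and a vertex is impure exactly when it carries a corner.

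The *augmented link* $\operatorname{Lk}^+(v)$ is obtained from the link of $v$ by adding, for each vertex of $\Lambda$ over $v$, a complete graph on the images of its outgoing edges. Call $v$ *good* if every edge at $v$ carries at least two sides and $\operatorname{Lk}^+(v)$ is nonempty, connected and without cut vertices.

**Lemma 2.4.** *A connected marked complex whose vertices are all good is irreducible.*

*Proof.* This is immediate if $\Lambda=\varnothing$. Otherwise let $\Lambda'$ be any component of $\Lambda$. It covers the 1-skeleton of a component of $Q$. By (Q1), $\pi_1\Lambda'$ is non-cyclic, and hence so is $\pi_1\Gamma$. Pulling back a visibly irreducible unfolding of $Q$ shows that $\Lambda'$, with its marked faces, is irreducible.

Suppose that $\pi_1\Gamma$ is a nontrivial free product with every face conjugate into a factor. By Kurosh's theorem and Lemma 2.1, each $\pi_1\Lambda'$ is conjugate into a factor.

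Since $\Lambda$ is finite and has no leaves, every reduced path of length two in $\Lambda$ lies on an immersed loop. Attach faces to $Y$ along finitely many such loops, covering all these paths. The resulting 2-complex is visibly irreducible, yet all its faces are conjugate into factors. This contradicts Lemma 2.1. So there is no such splitting, and $Y$ is irreducible by Lemma 2.1. ∎

## 3. Curvature of complexes with boundary

We will cut complexes into pieces and reglue them. To preserve essentiality we need a local certificate of $\pi_1$-injectivity.

Let $p:\Gamma\to\bar\Gamma$ be a map of finite graphs. For an oriented edge $e$ of $\bar\Gamma$, let $E(e)$ be the set of oriented edges over $e$. Suppose each $E(e)$ has an equivalence relation $\sim_e$.

For a vertex $u$ of $\bar\Gamma$, define a bipartite graph $\Theta_u$. Its vertices are the elements of $p^{-1}(u)$ and the $\sim_e$-classes for all $e$ starting at $u$. For each such $e$, each $a\in E(e)$ gives an edge from the initial vertex of $a$ to the class of $a$. The relations form a *certificate* if, for every $u$:

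- **(C1)** $\Theta_u$ is a forest.
- **(C2)** Suppose $e$ ends at $u$ and $a,b\in E(e)$. If the terminal vertices of $a$ and $b$ are joined in $\Theta_u$ by a possibly trivial path using no edge of $E(\bar e)$, then $a\sim_e b$.

**Lemma 3.1.** *The map $p$ is $\pi_1$-injective on each component if and only if it has a certificate.*

*Proof.* We may assume that $\bar\Gamma$ is connected. Let $T$ be its universal cover and $\Gamma_T=\Gamma\times_{\bar\Gamma}T$. The injectivity condition says that $\Gamma_T$ is a forest. We identify the fibres of $\Gamma_T\to T$ with those of $p$.

Suppose that $\Gamma_T$ is a forest. Lift $e$ to $T$, and let $T_e$ be the half-tree into which the lift points. Declare $a\sim_e b$ if their terminal vertices lie in the same component of the preimage of $T_e$. This does not depend on the lift. The graph $\Theta_u$ is obtained from a subgraph of $\Gamma_T$ by collapsing disjoint subtrees, which gives (C1). A path as in (C2) yields a path over $T_e$, which gives (C2).

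Conversely, suppose we have a certificate. Let $\gamma$ be a reduced path in $\Gamma_T$ with both endpoints over a vertex $\tilde u\in T$ above $u$. Cutting at its visits to this fibre gives
$$\gamma=(a_1\gamma_1\bar b_1)\cdots(a_k\gamma_k\bar b_k).$$
Here $a_j$ and $b_j$ lie over the same edge of $T$, a lift of some $e_j$, and $\gamma_j$ does not pass over that edge.

We claim that $a_1\bar b_1\cdots a_k\bar b_k$ is a reduced path in $\Theta_u$. Since $\gamma$ is reduced, $b_j\ne a_{j+1}$. It remains to show that $a_j\sim_{e_j}b_j$ and $a_j\neq b_j$.

By induction on length, the claim holds for $\gamma_j$. It gives a reduced path, avoiding $E(\bar e_j)$, between the terminal vertices of $a_j$ and $b_j$. Thus $a_j\sim_{e_j}b_j$ by (C2). If $\gamma_j$ is nontrivial, so is this path, and its endpoints differ by (C1). If $\gamma_j$ is trivial, then $a_j\ne b_j$ because $\gamma$ is reduced. This proves the claim.

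By the claim and (C1), no nontrivial reduced path in $\Gamma_T$ is closed. ∎

**Proposition 3.2.** *There are $\varepsilon,C>0$ with the following property. If $Y$ is a marked complex and every vertex outside a set $S$ of vertices is good, then*
$$\tau(Y)+\varepsilon\, i(Y)\le C|S|.$$

*Proof.* An edge carrying no side has both ends in $S$. Delete all such edges, which only increases $\tau$. Choose $p:\Gamma\to\bar\Gamma$ as in the definition of essential, replace $\bar\Gamma$ by the image of $p$, and choose a certificate.

*Blocks.* The *block* at a vertex $u$ of $\bar\Gamma$ consists of:

- the star of half-edges at $u$, with its map to $X^1$;
- the parts of $\Gamma$, $W$ and $\Lambda$ over this star, with all their structure maps;
- the relations $\sim_e$ and $\sim_{\bar e}$ for each $e$ starting at $u$.

The *cross-section* $t(e)$ of an oriented edge $e$ is the isomorphism type of the corresponding data over $e$, including both relations and the image of $e$ in $X^1$. Write $\bar t$ for the reverse of a cross-section $t$. Then $\bar t\ne t$.

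Let $N$ be the number of corners of $X$. Since $W$ embeds in $\bar\Gamma\times_{X^1}W_X$, there are at most $N$ corners over each vertex of $\bar\Gamma$ and at most $N$ sides over each edge. Every edge of $\Gamma$ or $\Lambda$ carries a side. Every vertex of $\Lambda$, and every vertex of $\Gamma$ outside $S$, carries a corner. So blocks at vertices outside $p(S)$ have uniformly bounded size.

Let $\mathcal B$ be the finite set of isomorphism types of such blocks, for all choices of $Y$, $S$, $p$ and certificate. Define a linear map $\partial$ from $\mathbb R^{\mathcal B}$ to the vector space with basis the cross-sections, by sending the block at $u$ to
$$\sum_{e\text{ starting at }u}\big(t(e)-\overline{t(e)}\big).$$

Both $i$ and $\tau$ are sums of contributions of vertices of $\Gamma$. For $\tau$, a vertex $v$ contributes $1-\frac12\operatorname{val}(v)$, plus $1/\ell$ for each corner at $v$ that lies over a face of $X$ of perimeter $\ell$. So $i$ and $\tau$ define linear functionals on $\mathbb R^{\mathcal B}$.

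*Regluing.* Let $\mathcal K=\{x\ge0:\partial x=0\}$, and let $x\in\mathcal K$ be integral. Take $x_b$ copies of each block $b$. Half-edges of type $t$ can be paired with half-edges of type $\bar t$, and we glue each pair by an isomorphism of cross-sections.

The certificate conditions can be checked within individual blocks. So can goodness, and so can every condition in the definition of a marked complex other than $\pi_1$-injectivity. By Lemma 3.1, the result is a marked complex whose vertices are all good. Its components are irreducible by Lemma 2.4. Hence (Q3) gives $\tau(x)\le0$, and $i(x)=0$ if $\tau(x)=0$.

*Duality.* The cone $\mathcal K$ is generated by finitely many integral vectors. So there is $\varepsilon>0$ with $\tau+\varepsilon i\le0$ on $\mathcal K$. By Farkas' lemma, there is a linear functional $\phi$ such that
$$\tau(x)+\varepsilon i(x)\le\phi(\partial x)\qquad\text{for all }x\ge0.$$

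Now let $x$ count the blocks of the given complex $Y$ at vertices outside $p(S)$. An edge of $\bar\Gamma$ with neither end in $p(S)$ contributes zero to $\partial x$. Hence $\phi(\partial x)=O(|S|)$. Only $O(|S|)$ vertices, half-edges and corners lie over $p(S)$, so $\tau(Y)-\tau(x)$ and $i(Y)-i(x)$ are also $O(|S|)$. The result follows. ∎

## 4. Three constructions

### Folding

For $H\le G$, write $X_H=H\backslash\widetilde X$. The following lemma is standard; compare [LW2].

**Lemma 4.1.** *Let $H$ be generated by $r$ elements, and let $A\subset X_H$ be a finite subcomplex. The inclusion factors as $A\hookrightarrow Y\to X_H$, where $Y$ is finite, connected and immersed, and $\pi_1Y$ is generated by $r$ elements. In particular, $\chi(Y)\ge1-r$.*

*Proof.* Enlarge $A$ so that it is connected and contains $r$ loops generating $H$. Each generator of $\pi_1A$ is homotopic in $X_H$ to a word in these loops. Attach to $A$ an abstract copy of a van Kampen diagram for each such homotopy. The fundamental group of the result is generated by the $r$ loops.

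Fold the 1-skeleton over $X_H$ and identify duplicate faces. This operation is $\pi_1$-surjective and produces an immersion $Y\to X_H$. The map $A\to Y$ is injective because its composite to $X_H$ is. ∎

### Reduction

Let $Y$ be a marked complex whose unmarked faces have degree one, and let $S$ be a set of vertices. Repeatedly apply the first of the following moves that is available at some vertex $v\notin S$.

- **(M1)** If $v$ is isolated, delete it.
- **(M2)** If an edge at $v$ carries no side, delete it.
- **(M3)** If an edge at $v$ carries exactly one side, delete the edge and that face.
- **(M4)** If $\operatorname{Lk}^+(v)$ is a disjoint union of two nonempty subgraphs, split $v$ into two vertices accordingly.
- **(M5)** Suppose $\operatorname{Lk}^+(v)=L_1\cup L_2$, where $L_1\cap L_2$ is a single vertex $e$ and each $L_j$ has another vertex. Replace $v$ by $v_1,v_2$. Replace $e$ by edges $e_1,e_2$ that start at $v_1,v_2$ and end at the terminal vertex of $e$. Every other oriented edge in $L_j$ now starts at $v_j$.

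The first three moves do not touch the image of $\Lambda$ or any marked face. In the last two, $W$ and $\Lambda$ lift to the new graph, by the definition of the augmented link. The map from the new graph to the old one is an immersion in (M1)–(M4) and a homotopy equivalence in (M5). So each move produces a marked complex. No move splits a vertex of $S$ or alters an edge with both ends in $S$.

Let $u(Y)$ be the number of components disjoint from $S$.

**Lemma 4.2.** *The process terminates in a marked complex $Y'$ whose vertices outside $S$ are good, and*
$$\tau(Y')-u(Y')\ge\tau(Y)-u(Y).$$

*Proof.* Move (M3) reduces the number of faces. While the faces stay fixed, (M4) and (M5) increase the number of vertices carrying a corner, which is bounded. Moves (M1) and (M2) preserve that number and remove cells. So the process terminates, and then every vertex outside $S$ is good.

Move (M1) lowers both $\tau$ and $u$ by one. Moves (M2) and (M4) raise $\tau$ by one and $u$ by at most one. Moves (M3) and (M5) change neither. ∎

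We recover a known consequence of $\rho_+(X)\le0$ [W1].

**Lemma 4.3.** *Every finite connected 2-complex $Y$ immersed in $X$ has $\chi(Y)\le1$. The group $G$ is torsion-free.*

*Proof.* Reduce $Y$ with $S=\Lambda=\varnothing$. By (Q3), $\chi(Y)-1\le\tau(Y')-u(Y')\le0$. If $\chi(Y)=1$, then $Y'$ is empty and every move (M2) or (M4) disconnects a component. Reversing the moves then shows that $Y$ is contractible.

Suppose $g^k=1$ with $k\ge1$. Carry out the construction of Lemma 4.1 for $\langle g\rangle$, with $A$ containing the chosen generating loop and a null-homotopy of its $k$th power. This gives $Y$ with $\pi_1Y=\langle g\rangle$. Then $\chi(Y)\ge1$, so $Y$ is contractible and $g=1$. ∎

### Completion

The next lemma will let us treat an arbitrarily long path in $Q$ as having bounded cost.

**Lemma 4.4.** *Let $Y_0$ be a finite connected 2-complex immersed in $X$. Let $M$ be a union of $k$ components of $Y_0\times_XQ$. There is a connected marked complex $Y_1\supset Y_0$, with $\Lambda\supset M^1$, whose unmarked faces are faces of $Y_0$, and such that*
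$$\tau(Y_1)=\chi(Y_0)-\chi(M)\ge\chi(Y_0)-k.$$

*Proof.* By (Q2), there is $R\ge1$ such that no reduced path of length $R$ in $X^1$ has two distinct lifts to $Q^1$.

Complete $\Gamma_0=Y_0^1$ to a covering of $X^1$ by attaching trees. Let $\Gamma^*$ be the $R$-neighbourhood of $\Gamma_0$ in this covering. Call its vertices at distance $R$ from $\Gamma_0$ *tips*. Let $\Lambda^*$ be the union of the components of $\Gamma^*\times_{X^1}Q^1$ that meet $M^1$.

A reduced path that leaves $\Gamma_0$ never returns. So $\Lambda^*$ is $M^1$ with trees attached, and $M^1$ is the full preimage of $\Gamma_0$ in $\Lambda^*$. The immersion $\Lambda^*\to Q^1$ is locally bijective except possibly over tips. A vertex of $\Lambda^*$ over a tip determines a lift to $Q^1$ of the length-$R$ path from $\Gamma_0$ to that tip. Hence there is at most one such vertex over each tip.

Complete each component of $\Lambda^*$ to a finite connected covering of a component of $Q^1$, as in Stallings' proof of M. Hall's theorem [Sta]. Let $\Lambda$ be the disjoint union of these coverings, and put $\Gamma_1=\Gamma^*\cup_{\Lambda^*}\Lambda$.

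New edges meet $\Gamma^*$ only at tips. At such a tip, the edges of $\Gamma_1$ are exactly those coming from the unique vertex of $\Lambda$ over it. Thus $\Gamma_1\to X^1$ is an immersion. Also, $\Lambda$ embeds in $\Gamma_1\times_{X^1}Q^1$.

The faces of $Y_0$ and the cycles of $W_\Lambda$ are therefore components of $\Gamma_1\times_{X^1}W_X$. Take their union as the faces of $Y_1$. The faces common to both families are precisely those of $M$. By (Q1), $W_\Lambda$ has area $-\chi(\Lambda)$. Finally,
$$\chi(\Gamma_1)=\chi(\Gamma_0)+\chi(\Lambda)-\chi(M^1).$$
Adding the areas gives $\tau(Y_1)=\chi(Y_0)-\chi(M)$. By Lemma 4.3, $\chi(M)\le k$. ∎

## 5. An isoperimetric inequality for orbits

From now on, chains have coefficients in $\mathbb F_2$ and are identified with finite sets of cells.

For $K\le G$, let $Q_K=X_K\times_XQ$, with projection $q:Q_K\to X_K$. Its components are called *sheets*. Form $\widehat X_K$ from $X_K$ by attaching, along $q$, the cone on the 1-skeleton of each sheet.

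Write $\widehat X$ for the case of the trivial subgroup. It is simply connected, and $\widehat X_K=K\backslash\widehat X$. The group $G$ acts on $\widehat X$ with finitely many orbits of cells, and freely away from the cone vertices. The stabilizers of cone vertices are the conjugates of the subgroups in Theorem 2.3. Fix $L\ge3$ such that, in every $\widehat X_K$, each 2-cell has perimeter at most $L$ and each edge lies in at most $L$ 2-cells.

For $K\le H$ and a chain $x$ in $\widehat X_K$, let $|x|_H$ be the number of cells of $\widehat X_H$ in the image of the *set* $x$. There is no cancellation in this count.

**Theorem 5.1.** *Let $K\le H\le G$ each be generated by at most $r$ elements, where $r\ge1$. If a 1-cycle $\hat c$ in $\widehat X_K$ is a boundary, then $\hat c=\partial\hat z$ for a 2-chain $\hat z$ with*
$$|\hat z|_H\le C\big(|\hat c|_H+r\big).$$

*Proof.* Put $m=|\hat c|_H$. Write $\hat c=\partial(z+\operatorname{Cone}\lambda)$, with $z\in C_2(X_K)$ and $\lambda\in C_1(Q_K)$. Then
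$$\hat c=c+\operatorname{Cone}(\partial\lambda),\qquad\text{where }c=\partial z+q\lambda.$$

*Step 1: bounding the number of sheets.* In a sheet whose cone vertex does not lie on $\hat c$, the chain $\lambda$ restricts to a cycle. Since $\dim H_1(X_K;\mathbb F_2)\le r$, some collection of at most $r$ of these cycles has the same total homology class as all of them. Discard the others from $\lambda$, and adjust $z$ so that $c$ is unchanged. Now $\lambda$ lies over at most $m+r$ sheets of $Q_H$.

*Step 2: passing to a marked complex.* Choose a finite subcomplex $A\subset X_H$ containing the images of all cells of $z$ and $\lambda$. Take it large enough that $\lambda$ lies over at most $m+r$ components of $A\times_XQ$. Lemma 4.1 gives $Y_0\supset A$. Apply Lemma 4.4 to the components of $Y_0\times_XQ$ below $\lambda$. We obtain a connected marked complex $Y_1$, with 1-skeleton $\Gamma_1$, such that
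$$\tau(Y_1)\ge1-m-2r.$$
Let $S\subset A$ consist of the images of the non-cone endpoints of edges of $\hat c$. Then $|S|\le2m$.

Pull back the covering $X_K\to X_H$ to $Y_0^1$. Extend it to a covering of $\Gamma_1$, using a continuous retraction $\Gamma_1\to Y_0^1$. Every graph mapping to $\Gamma_1$ inherits a covering, which we denote by a tilde.

Since $A$ embeds in $Y_0$, we may regard $c$ as a chain in $\widetilde\Gamma_1$ and $\lambda$ as a chain in $\widetilde\Lambda$. The boundary cycles of the faces of $z$ form a cycle $\zeta$ in $\widetilde W$. For $\Gamma=\Gamma_1$ we have
$$c+\zeta+\lambda=0\quad\text{after pushing forward to }C_1(\widetilde\Gamma).\tag{$*$}$$
Here $c$ lies over edges with both ends in $S$, and $\partial\lambda$ lies over $S$.

*Step 3: reduction preserves $(*)$.* Reduce $Y_1$ relative to $S$. Moves (M1), (M2) and (M4) clearly preserve $(*)$.

In (M3), each lift of the deleted edge carries exactly one edge of $\widetilde W$ and no term of $c$ or $\lambda$. By $(*)$, the cycle $\zeta$ vanishes on all these edges of $\widetilde W$. It therefore vanishes over the whole deleted face. So no face below $z$ is ever deleted.

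In (M5), consider the sum $c+\zeta+\lambda$ in the new graph. Its boundary lies over $S$, where the map to the old graph is bijective, so the sum is a cycle. That map is a homotopy equivalence of graphs, as is its lift to the coverings. It sends the cycle to zero, so the cycle is zero.

Let $Y'=(\Gamma,W)$ be the final complex, and let $V$ be the union of $S$ and the impure vertices. By Lemma 4.2, $\tau(Y')\ge-m-2r$. Proposition 3.2 then gives
$$|V|\le C(m+r).$$
Each vertex carries boundedly many corners. Hence only $O(m+r)$ corners, sides and edges of $\Lambda$ are incident to $V$.

*Step 4: the filling.* Write $z=z_0+qz_1$, where $z_1\in C_2(Q_K)$ and no face of $z_0$ lies over a face of $Q$. Put
$$\mu=\lambda+\partial z_1,\qquad\hat z=z_0+\operatorname{Cone}\mu.$$
Then $\partial\hat z=\hat c$.

A face of $A$ below $z_0$ survives in $Y'$, and all its corners lie at impure vertices. So $|z_0|_H=O(m+r)$.

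The chain $\mu$ is the sum of the images in $Q_K$ of the edges of $\lambda$ and of those edges of $\zeta$ that lie over $W_Q$. Group these terms according to the edge $a$ of $\widetilde\Gamma$ below them.

Suppose that $a$ has an endpoint not lying over $V$. Then $a\notin c$. By purity, and because $Q\to X$ is an immersion, all sides on $a$ map to the same edge of $Q$. So do all edges of $\widetilde\Lambda$ on $a$, since they carry marked sides. Thus all terms of $\zeta$ and $\lambda$ on $a$ have the same image in $Q_K$. Their number is even by $(*)$, so they cancel in $\mu$.

Every remaining term lies over a side of $Y'$, or an edge of $\Lambda$, incident to $V$. That side or edge determines the image of the term in $Q_H$. Hence $|\operatorname{Cone}\mu|_H=O(m+r)$. ∎

## 6. Proof of Theorem 2.3 and Theorem A

Distances are measured in 1-skeleta.

### Relative hyperbolicity

For groups, homological isoperimetric inequalities are known to imply hyperbolicity [Ger, KK]. We need a version without a group action or local finiteness. Its proof uses the usual truncation of a triangle, as in [BH, III.H.2].

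**Lemma 6.1.** *Let $Z$ be a connected 2-complex whose 2-cells have perimeter at most $L$. Suppose that every 1-cycle $c$ bounds a 2-chain with at most $a|c|$ cells, where $a\ge1$. Then $Z^1$ is $\delta$-hyperbolic, with $\delta$ at most a universal multiple of $aL^2$.*

*Proof.* It suffices to consider geodesic triangles whose corners are vertices. For such a triangle, let $D$ be the greatest distance from a vertex on one side to the union of the other two. Fix a bound on the perimeter, and choose a triangle $xyw$ maximizing $D$ subject to that bound. We show that $D\le30aL^2+1$.

Let $p\in[x,y]$ be at distance $D$ from $[x,w]\cup[w,y]$. Call a path *distant* if it stays at distance at least $D$ from $p$. Let $x'\in[x,p]$ be at distance $\min\{2D,d(x,p)\}$ from $p$. A shortest path from $x'$ to $[x,w]\cup[w,y]$ is distant and has length at most $D$. Call its endpoint $x''$, and define $y',y''$ likewise. Then $d(x'',y'')\le6D$.

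There is a distant path of length at most $24D$ from $x''$ to $y''$. If they lie on one side, follow that side. Otherwise, if $d(x'',w)\le8D$, go through $w$. In the remaining case, let $v\in[x'',w]$ be at distance $8D$ from $x''$. The triangle $x''y''w$ has perimeter no larger than $xyw$, and $v$ is at least $2D$ from $[x'',y'']$. So $v$ is within $D$ of some $v'\in[y'',w]$. The path through $x'',v,v',y''$ is distant and has length at most $8D+D+15D$.

We obtain a closed path of length at most $30D$, consisting of $[x',y']$ and a distant path. Its cycle bounds a chain $z$ with $|z|\le30aD$.

For $0\le t<D$, let $E_t$ be the set of edges joining the spheres of radii $t$ and $t+1$ about $p$. The cycle contains exactly two edges of $E_t$, and they are $2t$ apart. The boundary of every 2-cell crosses $E_t$ an even number of times. So these two edges are joined by a sequence of cells of $z$ in which consecutive cells share an edge of $E_t$. Thus at least $2t/L$ cells of $z$ meet $E_t$. Each cell meets at most $L$ of the sets $E_t$. Summing over $t$ gives $D(D-1)/L^2\le30aD$. ∎

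Divide a 2-chain $z$ into *pieces*, the classes of the equivalence relation generated by sharing an edge. Boundaries of distinct pieces have no edge in common, so each is a subcycle of $\partial z$. In particular, if $\partial z$ is a circuit, that is, an embedded loop, then it is the boundary of a single piece.

Apply Theorem 5.1 with $K=H=1$. By Lemma 6.1, $\widehat X^1$ is hyperbolic. Moreover, a circuit of length $k$ bounds a piece with $O(k)$ cells. Each edge lies in at most $L$ cells, so only finitely many circuits of length $k$ contain a given edge. In other words, $\widehat X^1$ is *fine*.

Thus $G$ acts on a connected, fine, hyperbolic graph with trivial edge stabilizers and finitely many edge orbits. This is Bowditch's definition of relative hyperbolicity [Bow, Hru], and proves the first assertion of Theorem 2.3. If $Q=\varnothing$, then $G$ is hyperbolic.

### Displacement

Let $H\le G$ be finitely generated. Choose a connected subgraph $B\subset X_H^1$ with at most $n$ edges, $n\geq1$, such that $\pi_1B\to H$ is onto. Then $H$ is generated by $n$ elements, and the preimage $\widetilde B\subset\widetilde X$ is connected.

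**Lemma 6.2.** *For $1\ne h\in H$ and every vertex $y$ of $\widehat X$,*
$$d(y,\widetilde B)\le C\big(d(y,hy)+n\big).$$

*Proof.* By Lemma 4.3, $K=\langle h\rangle$ is infinite cyclic. In a fine graph, two vertices are joined by only finitely many geodesics. Since edge stabilizers are trivial, an element of infinite order fixes at most one vertex. So either $K$ acts freely on $\widehat X$, or it fixes one cone vertex $v$ and acts freely elsewhere.

Remove the open star of $v$, if $v$ exists, and let $U\subset\widehat X_K$ be the quotient of what remains. This infinite cyclic covering of $U$ defines a class $\omega\in H^1(U;\mathbb F_2)$.

Let $\beta$ be the cycle in $\widehat X_K$ given by a path in $\widetilde B$ from a vertex to its $h$-translate. Then $\omega(\beta)=1$ and $|\beta|_H\le n$. Since $\widehat X$ is simply connected, any path from a vertex to its $h$-translate gives a cycle homologous to $\beta$ in $\widehat X_K$.

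Suppose $v$ exists. The constant path at $v$ shows that $\beta$ is a boundary. By Theorem 5.1, $\beta=\partial z$ with $|z|_H\le Cn$. The class $\omega$ is nonzero on the boundary of some piece of $z$. That piece contains an edge of $\beta$. It cannot lie in $U$, so it also contains a triangle at $v$. Its image in $\widehat X_H$ is connected and has at most $Cn$ 2-cells. Therefore
$$d(v,\widetilde B)\le Cn.$$

Now take a geodesic from $y$ to $hy$. If it meets $\widetilde B$ or $v$, we are done. Otherwise it gives a cycle $\alpha$ in $U$, disjoint from $\beta$, with $\omega(\alpha)=1$. By Theorem 5.1,
$$\alpha+\beta=\partial z,\qquad|z|_H\le C(d(y,hy)+n).$$
Let $z'$ be the union of the pieces of $z$ containing an edge of $\alpha$. If $z'$ contains no edge of $\beta$, then $\partial z'=\alpha$, so $z'$ does not lie in $U$. In either case, some piece joins $\alpha$ to $\beta$ or to $v$. Projecting that piece to $\widehat X_H$ proves the lemma. ∎

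### Quasiconvexity

**Lemma 6.3.** *There is an integer $D=O(n)$ such that every geodesic of $\widehat X^1$ between vertices of $\widetilde B$ stays within $D$ of $\widetilde B$.*

*Proof.* Let $Z=\widehat X_H\cup\operatorname{Cone}(B)$, and let $c\ne0$ be a 1-cycle in $Z$. The graph $B$ is connected and $H_1(B)\to H_1(\widehat X_H)$ is onto. So we can add to $c$ the boundary of a chain in $\operatorname{Cone}(B)$ to obtain a boundary in $\widehat X_H$ with at most $|c|+n$ edges. By Theorem 5.1 with $K=H$, the cycle $c$ bounds a chain with $O(|c|+n)$ cells, hence with $O(n|c|)$ cells. By Lemma 6.1, $Z^1$ is $\delta$-hyperbolic for a positive integer $\delta=O(n)$.

Put $k=12\delta$. By Lemma 6.2, there is an integer $D_0=O(n)$, greater than $k+2$, such that
$$d(y,\widetilde B)>D_0\quad\Longrightarrow\quad d(y,hy)>2k+4\ \text{ for all }1\ne h\in H.$$

Let $\gamma$ be a maximal subpath of the given geodesic whose vertices are all more than $D_0$ from $\widetilde B$. Each subpath $[x,y]$ of $\gamma$ with at most $k+2$ edges projects to a geodesic in $Z$. Indeed, a shorter path in $Z$ would be too far from $B$ to enter its cone. It would therefore lift to a path from $x$ to some $hy\ne y$. Then $d(y,hy)\le2k+4$, a contradiction.

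So $\gamma$ projects to a $12\delta$-local geodesic, which is a $(2,2\delta)$-quasigeodesic by [BH, Theorem III.H.1.13]. Its endpoints are at most $2D_0+4$ apart in $Z$, through the cone on $B$. Hence $\gamma$ has length $O(n)$. ∎

If $Q=\varnothing$, take $B$ to be the union of the lifts of the generating loops. Then $\widetilde B$ lies within $n$ of the $H$-orbit of the base vertex. This completes the proof of **Theorem A**.

For the relative statement we use the characterization in [MW1]: $H$ is relatively quasiconvex if $\widehat X^1$ has a nonempty, connected, quasi-isometrically embedded, $H$-invariant subgraph with finitely many $H$-orbits of edges.

Let $\mathcal L$ be the union of $\widetilde B$ and all geodesics between its vertices. It is connected and $H$-invariant. Let $e\not\subset\widetilde B$ be an edge of one of these geodesics.

From each end of $e$, follow the geodesic away from $e$ until reaching $\widetilde B$ or travelling $D+1$ steps. In the latter case, continue to $\widetilde B$ by a shortest path, which has length at most $D$. The two resulting paths are disjoint, by the triangle inequality. After erasing loops, they form with $e$ an arc of length at most $4D+3$ that meets $\widetilde B$ exactly in its endpoints.

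Close this arc by an arc in $\widetilde B$. We obtain a circuit $c$, containing $e$ and an edge of $\widetilde B$, with $|c|_H\le4D+3+n$. By Theorem 5.1 with $K=1$, the circuit bounds a single piece $z$ with $|z|_H=O(n)$.

So in $\widehat X_H$ the image of $e$ is joined to an edge of $B$ by a sequence of $O(n)$ 2-cells in which consecutive cells share an edge. Every edge lies in at most $L$ 2-cells, so there are only finitely many possibilities for the image of $e$.

Thus $\mathcal L$ has finitely many $H$-orbits of edges. In particular, its vertices are within bounded $\mathcal L$-distance of $\widetilde B$. Distances between vertices of $\widetilde B$ are the same in $\mathcal L$ as in $\widehat X^1$. Hence $\mathcal L$ is quasi-isometrically embedded, and **Theorem 2.3** is proved. ∎

## 7. One-relator groups

A malnormal family of nontrivial cyclic subgroups $\langle v_j\rangle$ of a free group $E$ is *independent* if $E=E'*\langle v_k\rangle$ for some $k$, with every other $v_j$ conjugate into $E'$. Otherwise it is *dependent*. We use the dependence theorem of Louder and Wilton in the following form.

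**Theorem 7.1** ([LW1, Theorem 1.16]). *Let $E_1,\dots,E_l$ be finitely generated subgroups of a free group $F$, and let $1\neq w\in F$. For each $i$, let $\{\langle v_{ij}\rangle\}_j$ be a nonempty, finite, malnormal, dependent family in $E_i$. Suppose that $v_{ij}=g_{ij}w^{n_{ij}}g_{ij}^{-1}$, with $n_{ij}\ge1$ and $g_{i1}=1$. If $F'$ is generated by $w$, the $E_i$ and the $g_{ij}$, then*
$$\operatorname{rk}F'-2+\sum_{i,j}n_{ij}\le\sum_i(\operatorname{rk}E_i-1).$$

*Proof of Theorem B.* We may assume that $w$ is cyclically reduced. It is not a proper power, since $\pi(w)=2$. Let $X$ be the presentation complex.

We first recall the properties of $J$ from [LW1]. Let $\mathcal J$ be the set of rank-two subgroups containing $w$ as an imprimitive element. In such a subgroup, $w$ lies in no proper free factor. So its Stallings graph is a quotient of the $w$-cycle, and $\mathcal J$ is finite.

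Imprimitivity passes to overgroups. Theorem 7.1 with $l=2$ shows that the join of two members of $\mathcal J$ has rank two. So $\mathcal J$ has a largest member $J$. If $J\cap gJg^{-1}\ne1$, then $\langle J,g\rangle$ is a proper free quotient of a free group of rank three. It therefore belongs to $\mathcal J$, and $g\in J$. Thus $J$ is malnormal.

Let $Q$ be the core graph of $J$ with one face attached along $w$. Lemma 2.1 gives (Q1), and malnormality gives (Q2).

To check (Q3), let $Y=(\Gamma,W)$ be connected, irreducible and essential, and put $E=\pi_1\Gamma\le F$. Its faces represent elements $v_j=g_jw^{n_j}g_j^{-1}$, and after conjugating $E$ we may take $g_1=1$. Essentiality says that $\langle v_j\rangle=E\cap g_j\langle w\rangle g_j^{-1}$ and that the double cosets $Eg_j\langle w\rangle$ are distinct. So the family is malnormal. It is dependent by Lemma 2.1. Theorem 7.1 gives
$$\tau(Y)=1-\operatorname{rk}E+\sum_jn_j\le2-\operatorname{rk}F'.$$

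If $w$ were primitive in $F'$, Kurosh's theorem would make the family independent in $E$. So $w$ is imprimitive in $F'$. Hence $\operatorname{rk}F'\ge2$ and $\tau(Y)\le0$.

If $\tau(Y)=0$, then $F'\in\mathcal J$, so $E\le J$. Thus $\Gamma$ lifts to the covering of $X^1$ corresponding to $J$. Every edge of $\Gamma$ lies on a face, so the image lies in the core $Q^1$. By (Q2), the two maps $W\to Q^1$, through $\Gamma$ and through $W_X=W_Q$, agree. So $Y$ factors through $Q$.

This proves (Q3). The image of $\pi_1Q$ is conjugate to $P$, so Theorem 2.3 applies. ∎

*Proof of Corollary C.* If $\pi(w)\ne2$, then $G$ is hyperbolic and has solvable conjugacy problem. If $\pi(w)=2$, use Theorem B and Bumagin's theorem that solvability of the conjugacy problem passes from the peripheral subgroup to a relatively hyperbolic group [Bum].

The finitely generated intersection property passes from $G$ to its subgroup $P$. Conversely, suppose $P$ has it, and let $H_1,H_2\le G$ be finitely generated. They are relatively quasiconvex, hence so is $H_1\cap H_2$. Each of these three groups is hyperbolic relative to finitely many of its intersections with conjugates of $P$, representing all the infinite ones up to conjugacy [Hru].

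Peripheral subgroups of finitely generated relatively hyperbolic groups are finitely generated [Osi]. So each $H_i\cap P^g$ is finitely generated, and by hypothesis so is $H_1\cap H_2\cap P^g$. Thus $H_1\cap H_2$ is finitely generated relative to finitely many finitely generated subgroups, and is itself finitely generated. ∎

## References

- **[AW]** B. Abdenbi, D. T. Wise, *Negative immersions and finite height mappings*, arXiv:2309.15961.
- **[BH]** M. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.
- **[Bow]** B. Bowditch, *Relatively hyperbolic groups*, Internat. J. Algebra Comput. 22 (2012).
- **[Bum]** I. Bumagin, *The conjugacy problem for relatively hyperbolic groups*, Algebr. Geom. Topol. 4 (2004).
- **[Cal]** D. Calegari, *Stable commutator length is rational in free groups*, J. Amer. Math. Soc. 22 (2009).
- **[Ger]** S. Gersten, *Subgroups of word hyperbolic groups in dimension 2*, J. London Math. Soc. 54 (1996).
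- **[Hru]** G. C. Hruska, *Relative hyperbolicity and relative quasiconvexity for countable groups*, Algebr. Geom. Topol. 10 (2010).
- **[KK]** D. Kielak, P. Kropholler, *Isoperimetric inequalities for Poincaré duality groups*, Proc. Amer. Math. Soc. 149 (2021).
- **[L1]** M. Linton, *One-relator hierarchies*, Duke Math. J. 174 (2025).
- **[L2]** M. Linton, *The geometry of subgroups of mapping tori of free groups*, arXiv:2510.03145.
- **[LW1]** L. Louder, H. Wilton, *Negative immersions for one-relator groups*, Duke Math. J. 171 (2022).
- **[LW2]** L. Louder, H. Wilton, *Uniform negative immersions and the coherence of one-relator groups*, Invent. Math. 236 (2024).
- **[MW1]** E. Martínez-Pedroza, D. T. Wise, *Relative quasiconvexity using fine hyperbolic graphs*, Algebr. Geom. Topol. 11 (2011).
- **[MW2]** E. Martínez-Pedroza, D. T. Wise, *Coherence and negative sectional curvature in complexes of groups*, Michigan Math. J. 62 (2013).
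- **[OAI]** OpenAI, *Baumslag–Solitar-free one-relator groups are hyperbolic*, preprint, September 2026, github.com/openai/math.
- **[Osi]** D. Osin, *Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems*, Mem. Amer. Math. Soc. 179 (2006).
- **[Sta]** J. Stallings, *Topology of finite graphs*, Invent. Math. 71 (1983).
- **[TS]** N. Ta Shma, *Cycle counting and character expectations using alternating structures*, arXiv:2608.27593.
- **[W1]** H. Wilton, *Rational curvature invariants for 2-complexes*, arXiv:2210.09853.
- **[W2]** H. Wilton, *Rationality theorems for curvature invariants of 2-complexes*, arXiv:2210.09841.
- **[Wis]** D. T. Wise, *Sectional curvature, compact cores, and local quasiconvexity*, Geom. Funct. Anal. 14 (2004).
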